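\documentclass[a4paper,10pt]{amsart}
\usepackage[square,sort&compress]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\swapnumbers
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{The}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Rem}[subsection]{Remark}
\newtheorem{Defn}[subsection]{Definition}
\newtheorem{Assum}[subsection]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vv}[1]{\boldsymbol{#1}}
\newcommand{\md}{\partial^{\bullet}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}[1]{\par\smallskip\noindent\emph{Step #1:}\ }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The critical exponent on evolving domains]{The critical growth exponent for semilinear reaction-diffusion systems on evolving domains}
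\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of growth exponents for which a Lyapunov function and an intermediate sum condition guarantee global classical solutions of a reaction-diffusion system. The domain may undergo any sufficiently smooth deformation. Solutions are global if the order of the intermediate sums is at most a number $r_*$, which depends only on the dimension and on the ratio of the extreme diffusion coefficients. For every larger order we construct an autonomous, mass conserving system that blows up. The number $r_*$ is given by the anomalous exponent of Barenblatt's equation. It always exceeds $2$, and it exceeds $3$ in one dimension. The results are new on fixed domains too.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Reaction-diffusion systems (RDS's) have served as models of chemical and biological patterns since the work of \citet{Tur}. In many applications the tissue grows, shrinks or changes shape while the pattern forms, and one needs to know that the model has a solution for all time. The kinetics usually preserve positivity and control the total mass, or a more general Lyapunov function. These properties alone do not prevent blow-up \citep{PS97}. \citet{Mor} added the requirement that certain triangular combinations of the reaction terms, the \emph{intermediate sums}, grow at most like a power $r$ of the Lyapunov function. \citet{VLM} carried his theory over to domains $\Omega_t=\rho(t)\Omega_0\subset\R^n$. They obtained global existence for Lyapunov functions that are sums of powers, provided $r<2$, or $r<7/3$ if $n=1$.

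On fixed domains the range of $r$ has since been enlarged. Quadratic intermediate sums were treated by \citet{MT} for $n\le2$ and by \citet{BDD} for $n\le4$, and slightly supercubic ones by \citet{YKSTZ} for $n=1$. In arbitrary dimension, \citet{CGV}, \citet{Sou} and \citet{FMT} proved global existence when \emph{every} reaction term has quadratic, or slightly superquadratic, growth. Faster growth is allowed if the diffusion coefficients are close, as measured by a maximal regularity constant \citep{CDF,CMT}. For merely measurable coefficients depending on space and time, \citet{FMTY} allow $r<1+2/n$. In the opposite direction, \citet{PS23} give examples of blow-up, with growth close to quadratic when the dimension is large. On evolving domains, \citet{SP} study dilations with mass transport boundary conditions, and \citet{DAK} study two species under isotropic evolution. Both impose linear bounds on several weighted sums of the reaction terms, a hypothesis of a different kind from the one considered here. To our knowledge the optimal value of $r$ has not been found in any dimension, even on a fixed domain.

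In this article we find it. Let $d$ and $D$ be the smallest and the largest diffusion coefficient. Barenblatt's equation $\partial_\tau\phi=\max(d\Delta\phi,D\Delta\phi)$ has a positive self-similar solution with Gaussian tails that decays like $\tau^{-\sigma/2}$, and we set
\[
r_*=1+\frac{2}{n-\sigma}.
\]
We prove that \emph{solutions are global whenever $r\le r_*$}, in every dimension and for every sufficiently smooth evolution of the domain (Theorem \ref{thm:main}). We also prove that \emph{this fails for every $r>r_*$}, already for autonomous, mass conserving kinetics on a fixed ball (Theorem \ref{thm:blowup}). Since $r_*>2$, quadratic intermediate sums are admissible in all dimensions. For $n=3$, cubic intermediate sums guarantee global existence exactly when $D/d$ does not exceed an explicit number between $4.5$ and $4.6$.

The main idea is to use Barenblatt's solution, constructed by \citet{KPV}, as a backward kernel. This yields a monotonicity formula for the Lyapunov density. We exploit it through a small density criterion and a rescaling argument, following the pattern set for geometric flows by \citet{Str} and \citet{Hui}. The criterion comes from localising the duality method of \citet{HMP} and \citet{Mor}. In the counterexample we follow \citet{PS97,PS23} in choosing a self-similar solution first and the kinetics afterwards.

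The article is arranged as follows. In \S\ref{S2} we describe the model and the evolution of the domain. In \S\ref{S3} we collect the results that we quote, state the conditions on the kinetics and define $r_*$. Global existence is the subject of \S\ref{S4}, and \S\ref{S5} contains applications. In \S\ref{S6} we construct the solutions that blow up, and in \S\ref{S7} we discuss what remains open. The longer proofs are given in Appendices \ref{A}--\ref{D}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{RDS's on evolving domains}\label{S2}
Let $\Omega_0\subset\R^n$, $n\ge1$, be a bounded connected open set of class $C^{2+\alpha_0}$ for some $\alpha_0\in(0,1)$.

\begin{Assum}[Domain evolution]\label{as:dom}
We have $\Omega_t=X_t(\Omega_0)$ for $t\ge0$, where each $X_t$ is a diffeomorphism of $\R^n$ and $X_0$ is the identity. The derivatives $\partial_t^k\nabla_\xi^lX_t(\xi)$ exist and are continuous for $k\le2$ and $l\le3$. The flow velocity $\vv a$ is given by $\vv a(X_t(\xi),t)=\partial_tX_t(\xi)$.
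\end{Assum}

The concentrations $\vv u=(u_1,\dots,u_m)$ solve
\begin{equation}\label{eq:rds}
\begin{cases}
\mathcal L_iu_i:=\partial_tu_i+\nabla\cdot(\vv au_i)-D_i\Delta u_i=f_i(\vv u),&x\in\Omega_t,\ t>0,\\
\partial_\nu u_i=0,&x\in\partial\Omega_t,\ t>0,\\
u_i(\cdot,0)=u_i^0,&x\in\Omega_0.
\end{cases}
\end{equation}
Here $\nu$ is the outer normal, the $D_i$ are positive constants and $0\le u_i^0\in L_\infty(\Omega_0)$. We write
\[
d:=\min_iD_i,\qquad D:=\max_iD_i,\qquad\kappa:=D/d.
\]

\begin{Assum}[Positivity]\label{as:pos}
The function $\vv f:[0,\infty)^m\to\R^m$ is locally Lipschitz, and $f_i(\vv z)\ge0$ whenever $z_i=0$.
\end{Assum}

\subsection{Lagrangian transformation}
We identify functions of $(x,t)$ with functions of $(\xi,t)$ through $x=X_t(\xi)$. Sets are often described in the variable $\xi$, but $\nabla$, $\Delta$, $\partial_\nu$ and all integrals refer to $x$. The time derivative at fixed $\xi$ is $\md=\partial_t+\vv a\cdot\nabla$. In the variables $(\xi,t)$, and on bounded time intervals, $\mathcal L_i$ is uniformly parabolic with H\"older coefficients and $\partial_\nu$ is a regular oblique derivative.

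Let $v$ and $\varphi$ be of class $C^{2,1}$ up to the boundary, with $\partial_\nu v=0$. The transport theorem and Green's formula give
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\int_{\Omega_t}v\varphi=\int_{\Omega_t}\big(v(\md\varphi+D_i\Delta\varphi)+\varphi\,\mathcal L_iv\big)-D_i\int_{\partial\Omega_t}v\,\partial_\nu\varphi.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic theoretical setting}\label{S3}
We begin with two standard results. For the first, see \citet[Ch.~IV]{LSU} and \citet{DHP}.

\begin{The}[Linear theory]\label{thm:lin}
Let $T<\infty$, $1<p<\infty$, and let $c_0$ be H\"older continuous. For $\theta\in L_p(\Omega_0\times(0,T))$ the problem
\[
\md w+c_0w-D_i\Delta w=\theta,\qquad\partial_\nu w=0,\qquad w(\cdot,0)=0
\]
has a unique solution in $W^{2,1}_p(\Omega_0\times(0,T))$, and $\|w\|_{W^{2,1}_p}\le C\|\theta\|_{L_p}$. The solution is classical if $\theta$ is H\"older continuous, and nonnegative if $\theta\ge0$. The same holds with the direction of time reversed.
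\end{The}

A \emph{classical solution} of \eqref{eq:rds} on $[0,T)$ is bounded on $[0,T']$ for each $T'<T$, is $C^{2,1}$ up to the boundary for $t>0$, and attains its initial data in $L_2$. The usual contraction argument and the maximum principle give the following.

\begin{The}[Local existence]\label{thm:loc}
Under Assumptions \ref{as:dom} and \ref{as:pos}, Problem \eqref{eq:rds} has a unique nonnegative classical solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, the solution is unbounded.
\end{The}

\subsection{Lyapunov conditions}\label{ss:lyap}
Let $H(\vv z)=\sum_{i=1}^mh_i(z_i)$, where each $h_i\in C[0,\infty)\cap C^2(0,\infty)$ is nonnegative, convex and tends to infinity at infinity. We say that $\vv f$ satisfies the \emph{Lyapunov conditions of order $r$} if, for some such $H$, there are constants $K,q>0$ and $a_{ij}\ge0$, with $a_{jj}>0$, such that for all $\vv z\in(0,\infty)^m$ and $1\le j\le m$,
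\begin{align}
\nabla H(\vv z)\cdot\vv f(\vv z)&\le K(1+H(\vv z)),\label{L1}\\
\sum_{i=1}^ja_{ij}h_i'(z_i)f_i(\vv z)&\le K(1+H(\vv z))^r,\label{L2}\\
h_j'(z_j)f_j(\vv z)&\le K(1+H(\vv z))^q,\label{L3}\\
|z_jh_j'(z_j)|&\le K(1+h_j(z_j)).\label{L4}
\end{align}
The first three conditions are those of \citet{Mor}; the exponent $q$ is arbitrary. Condition \eqref{L4} controls the dilution term. It holds for the powers $z^{p_i}$, $p_i\ge1$, assumed by \citet{VLM}, and also for the entropy $z\log z-z+1$.

\subsection{Barenblatt's equation}
Let $F(s):=\max(ds,Ds)$ for $s\in\R$. The self-similar solution below is due to \citet{KPV}. We quote it in the form proved by \citet[Th.~1.1 and \S3]{AT}.

\begin{The}[Anomalous exponent]\label{thm:KPV}
There is a unique $\sigma>0$ for which
\begin{equation}\label{eq:profile}
F(\Delta\Phi)+\tfrac12y\cdot\nabla\Phi+\tfrac\sigma2\Phi=0\quad\text{in }\R^n,\qquad\Phi(0)=1,
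\end{equation}
has a solution with $0<\Phi\le Ce^{-c|y|^2}$ for some $C,c>0$. This solution is unique and of class $C^2$. The number $\sigma$ depends only on $n$ and $\kappa$, and is nonincreasing in $\kappa$.
\end{The}

Thus $\phi(y,\tau):=\tau^{-\sigma/2}\Phi(y/\sqrt\tau)$ solves $\partial_\tau\phi=F(\Delta\phi)$. If $\kappa=1$, it is a multiple of the heat kernel and $\sigma=n$.

\begin{Defn}[Critical exponent]
We set $\gamma:=n-\sigma$ and $r_*=r_*(n,\kappa):=1+2/\gamma$, with $r_*=\infty$ if $\kappa=1$.
\end{Defn}

We need the following facts. Several belong to the known theory of \eqref{eq:profile}, but we derive them all in Appendix \ref{A}.

\begin{Lem}[Profile and exponent]\label{lem:profile}
Let $\kappa>1$.
\begin{enumerate}[(i)]
\item $\Phi$ is radial and nonincreasing. For some $y_0>0$ we have $\Delta\Phi<0$ if $|y|<y_0$, and $\Delta\Phi>0$ if $|y|>y_0$.
\item $0<\gamma<\min(n,2)$ and $\gamma\le n(1-1/\kappa)$.
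\item $\Phi\le Ce^{-|y|^2/4D}$ and $|\nabla^k\Phi|\le C(1+|y|)^k\Phi$ for $k=1,2$.
\item $(n-\gamma)(2-\gamma)\le4\pi^2/(\log\kappa)^2$. Hence $\gamma\to\min(n,2)$ as $\kappa\to\infty$.
\item If $n=3$, then $\gamma\le1$ if and only if $\kappa\le\kappa_3$, where $\kappa_3\in(4.5,4.6)$ is the positive root of
\begin{equation}\label{eq:k3}
\sum_{k=1}^\infty\frac{(\kappa_3/2)^k}{(4k^2-1)\,k!}=1.
\end{equation}
\end{enumerate}
\end{Lem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global existence on evolving domains}\label{S4}
We argue by contradiction. Until the statement of Theorem \ref{thm:main}, and in Appendices \ref{B}--\ref{D}, we suppose that Assumptions \ref{as:dom} and \ref{as:pos} hold, that $\kappa>1$, that the Lyapunov conditions hold with $r\le r_*$, and that $T:=T_{\max}<\infty$.

On compact time intervals $f_i(\vv u)\ge-Cu_i$. By the strong maximum principle and Hopf's lemma, a component that is nonzero at some time is strictly positive afterwards. Moving the origin of time, we may therefore assume that $\vv u$ is $C^{2,1}$ on $\overline\Omega_0\times[0,T)$, and that each component is either strictly positive or identically zero there.

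\begin{Lem}[Lyapunov densities]\label{lem:red}
For $L$ large enough, set $v_i:=e^{-Lt}(1+h_i(u_i))$, $V:=\sum_iv_i$ and $g_i:=\mathcal L_iv_i$. Then $\partial_\nu v_i=0$ and, for $1\le j\le m$,
\begin{equation}\label{eq:red}
E:=-\sum_{i=1}^mg_i\ge0,\qquad\sum_{i=1}^ja_{ij}g_i\le CV^{r_*},\qquad g_j\le CV^q.
\end{equation}
In particular $\int_{\Omega_t}V$ is nonincreasing.
\end{Lem}
\begin{proof}
If $u_i>0$, then
\[
\mathcal L_i(1+h_i(u_i))=h_i'f_i+(\nabla\cdot\vv a)(1+h_i-u_ih_i')-D_ih_i''|\nabla u_i|^2.
\]
By convexity and \eqref{L4} we can choose $L$ so that $g_i\le e^{-Lt}h_i'f_i-Kv_i$.

If $u_i\equiv0$, then $f_i(\vv u)=0$, and the same inequality holds with $h_i'f_i$ read as $0$. Conditions \eqref{L1}--\eqref{L3} remain valid with this convention. Indeed, replace the vanishing coordinates of $\vv u$ by $\eps$. The corresponding $f_i$ are then $O(\eps)$, and $\eps h_i'(\eps)\to0$ because it lies between $h_i(\eps)-h_i(0)$ and $h_i(2\eps)-h_i(\eps)$.

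Since $V\ge e^{-LT}$, \eqref{eq:red} follows from \eqref{L1}--\eqref{L3}. The last assertion is \eqref{eq:transport} with $\varphi=1$.
\end{proof}

\begin{Defn}[Scale invariant norms]
For $Z=(\xi,t_0)$ with $\xi\in\overline\Omega_0$, let
\[
B_R(\xi):=\{\xi'\in\Omega_0:|\xi'-\xi|<R\},\qquad Q_R(Z):=B_R(\xi)\times(t_0-R^2,t_0).
\]
We only use cylinders with $R^2\le t_0\le T$ and $R\le R_0$, where $R_0\le1$ is a small constant depending on $\Omega_0$. For $1\le p<\infty$ we put
\[
N_p(Z,R):=R^{\gamma-(n+2)/p}\|V\|_{L_p(Q_R(Z))},\qquad\text{so that}\quad N_1(Z,R)=R^{-\sigma-2}\iint_{Q_R(Z)}V.
\]
\end{Defn}

The monotonicity formula of Appendix \ref{B} shows that the density $N_1$ stays bounded as $R\to0$. It leads to the next two statements, which are proved in Appendices \ref{C} and \ref{D}.

\begin{Prop}[Small density implies integrability]\label{prop:eps}
For each $p>(n+2)r_*$ there is $\eps_p>0$, independent of $Z$ and $R$, such that $N_1(Z,R)\le\eps_p$ implies $N_p(Z,R/8)\le1$.
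\end{Prop}

\begin{Prop}[Vanishing density]\label{prop:van}
For every $\xi\in\overline\Omega_0$ we have $N_1((\xi,T),\rho)\to0$ as $\rho\to0$.
\end{Prop}

The reason for Proposition \ref{prop:van} is that a positive density would force the slowest and the fastest species to separate across a sharp interface. The intermediate sum condition rules this out.

\begin{The}[Global existence up to the critical exponent]\label{thm:main}
Let Assumptions \ref{as:dom} and \ref{as:pos} hold, and let $\vv f$ satisfy the Lyapunov conditions of \S\ref{ss:lyap} with
\[
r\le r_*(n,\kappa).
\]
Then, for all bounded nonnegative initial data, Problem \eqref{eq:rds} has a unique global nonnegative classical solution.
\end{The}
\begin{proof}
Suppose that $T=T_{\max}<\infty$. If $\kappa=1$, the first inequality in \eqref{eq:red} still holds and reads $\mathcal L_1V\le0$. Hence $V$ is bounded by the maximum principle.

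Let $\kappa>1$ and $p>(n+2)r_*$. By Propositions \ref{prop:eps} and \ref{prop:van}, each $\xi\in\overline\Omega_0$ has a radius $R$ with $V\in L_p(Q_R(\xi,T))$. By compactness, $V\in L_p(\Omega_0\times(0,T))$, and this holds for all finite $p$. Let $w_i$ solve $\mathcal L_iw_i=CV^q$ with zero initial and Neumann data, where $C$ is the constant in \eqref{eq:red}. Theorem \ref{thm:lin} gives $w_i\in W^{2,1}_{n+2}\subset L_\infty$. By comparison, $v_i\le w_i+e^{t\|\nabla\cdot\vv a\|_\infty}\max v_i(\cdot,0)$, so $V$ is again bounded.

Since each $h_i$ tends to infinity, $\vv u$ is bounded on $[0,T)$. This contradicts Theorem \ref{thm:loc}.
\end{proof}

Parts (ii) and (v) of Lemma \ref{lem:profile} turn the theorem into explicit conditions.

\begin{Cor}[Explicit ranges]\label{cor:explicit}
The inequality $r\le r_*$, and hence the conclusion of Theorem \ref{thm:main}, holds in each of the following cases.
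\begin{enumerate}[(a)]
\item $r\le2$, for any $n$ and any diffusion coefficients.
\item $r\le3$ and $n=1$, for any diffusion coefficients.
\item $r\le3$, $n=3$ and $\kappa\le\kappa_3$.
\item $n(r-1)(\kappa-1)\le2\kappa$.
\end{enumerate}
\end{Cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{S5}
\subsection{Admissible domain evolution}
Assumption \ref{as:dom} covers the following motions.
\begin{itemize}
\item Isotropic evolution $X_t(\xi)=\rho(t)\xi$, with $\rho>0$ of class $C^2$ and $\rho(0)=1$. Thus Corollary \ref{cor:explicit} contains the main theorem of \citet{VLM}.
\item Anisotropic stretching and shear $X_t(\xi)=A(t)\xi$, with $A(t)$ invertible, of class $C^2$ and equal to the identity at $t=0$.
\item The flow of any smooth bounded velocity field. This includes bending, growth confined to a tip, and growth in one region with contraction in another.
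\end{itemize}

\subsection{Admissible kinetics}
The activator-depleted and Thomas models treated by \citet{VLM} have $r\le1$, so they are globally solvable under all these motions. We give three classes with larger $r$.
\begin{itemize}
\item \emph{Mass control.} Let $\vv f$ satisfy Assumption \ref{as:pos}, $f_i\le C(1+|\vv z|)^r$, and $\sum_ic_if_i\le C(1+|\vv z|)$ with $c_i>0$. Then $h_i(z)=c_iz$ and $a_{ij}=\delta_{ij}$ give the Lyapunov conditions of order $r$.

\item \emph{Entropy dissipation.} Let $\vv f$ be a polynomial of degree $r\ge1$ that satisfies Assumption \ref{as:pos} and $\sum_if_i\log(z_i/c_i)\le0$ with $c_i>0$. Take $h_i(z)=z\log(z/c_i)-z+c_i$. If $z_i\ge c_i$, then $h_i'f_i\le C(1+|\vv z|)^r\log(2+|\vv z|)\le C(1+H)^r$. If $z_i<c_i$, the same bound follows from $f_i\ge-Cz_i(1+|\vv z|)^{r-1}$. So the conditions of order $r$ hold with $a_{ij}=\delta_{ij}$.

\item \emph{A reversible reaction.} Consider $\sum_{i\le k}b_iS_i\rightleftharpoons\sum_{i>k}b_iS_i$, with $1\le k<m$ and integers $b_i\ge1$. The mass action kinetics are $f_i=b_iw$ for $i\le k$ and $f_i=-b_iw$ for $i>k$, where
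\[
w=k_-\prod_{i>k}z_i^{b_i}-k_+\prod_{i\le k}z_i^{b_i},\qquad k_\pm>0.
\]
Take $h_i(z)=z/(kb_i)$ for $i\le k$ and $h_i(z)=z/((m-k)b_i)$ for $i>k$, so that $\nabla H\cdot\vv f=0$. Let $a_{jj}=1$, let $a_{1j}=k/(m-k)$ for $j>k$, and let the other entries vanish. Each intermediate sum equals $w/k$ or $0$, so $r=\sum_{i>k}b_i$ is admissible.
\end{itemize}
In the last example, suppose one side of the reaction has at most two molecules. Then solutions are global in every dimension, whatever the other side and the diffusion coefficients. \citet{BDD} proved this, with two distinct molecules on that side, for fixed domains and $n\le4$. If one side has three molecules and $n=3$, solutions are global whenever $D\le4.5\,d$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up above the critical exponent}\label{S6}
We now show that the range of $r$ in Theorem \ref{thm:main} cannot be enlarged for any $n$ and $\kappa$.

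\begin{The}[Optimality of $r_*$]\label{thm:blowup}
Let $n\ge1$, $0<d<D$ and $r>r_*(n,D/d)$. Let $\Omega_t=\Omega$ be the unit ball, $m=5$, $D_2=D$ and $D_i=d$ for $i\ne2$. There is $\vv f\in C^\infty(\R^5;\R^5)$ satisfying Assumption \ref{as:pos} and
\[
\sum_{i=1}^5f_i(\vv z)=0,\qquad|\vv f(\vv z)|\le C(1+|\vv z|)^r,
\]
and there are smooth positive initial data, for which $T_{\max}=1$.
\end{The}

Such an $\vv f$ satisfies the Lyapunov conditions of order $r$ with $H(\vv z)=\sum_iz_i$.

\begin{proof}
The construction has four steps.

\Step1 We approximate \eqref{eq:profile} by a linear eigenvalue problem with smooth coefficients. For a radial function $\alpha$ with values in $[d,D]$, let
\[
W_\alpha(y):=\exp\int_0^{|y|}\frac{s\dif s}{2\alpha(s)},\qquad
\mathcal R_\alpha(\Psi):=\frac{2\int W_\alpha|\nabla\Psi|^2}{\int W_\alpha\Psi^2/\alpha}.
\]
Let $\alpha_*=d$ for $|y|<y_0$ and $\alpha_*=D$ otherwise. By Lemma \ref{lem:profile}(i), equation \eqref{eq:profile} reads $\nabla\cdot(W_{\alpha_*}\nabla\Phi)+\frac\sigma2W_{\alpha_*}\Phi/\alpha_*=0$. Testing with $\chi^2\Phi$, where $\chi\in C_c^\infty(\R^n)$, we find
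\[
\mathcal R_{\alpha_*}(\chi\Phi)=\sigma+\frac{2\int W_{\alpha_*}\Phi^2|\nabla\chi|^2}{\int W_{\alpha_*}\chi^2\Phi^2/\alpha_*}.
\]
By Lemma \ref{lem:profile}(iii), $W_{\alpha_*}\Phi^2$ is integrable. The hypothesis $r>r_*$ says that $\sigma<n-2/(r-1)$. We can therefore fix $\chi$ with $\mathcal R_{\alpha_*}(\chi\Phi)<n-2/(r-1)$. By dominated convergence, this inequality persists for some smooth radial $\alpha$ that takes values in the open interval $(d,D)$, is constant near $0$, and equals a constant $\alpha_\infty$ outside a ball.

Write $W=W_\alpha$. This weight is comparable to $e^{|y|^2/4\alpha_\infty}$, so $H^1(W\dif y)$ embeds compactly in $L_2(W\dif y)$ \citep{EK}. Hence $\mathcal R_\alpha$ has a smooth positive radial minimiser $\Psi$. Denoting the minimum by $n-\beta$, we have
\[
\nabla\cdot(W\nabla\Psi)+\frac{n-\beta}2\,\frac{W\Psi}\alpha=0,\qquad\beta>\frac2{r-1}.
\]

\Step2 We construct a self-similar pair of concentrations. The function $G:=W\Psi/\alpha$ satisfies $\nabla(\alpha G)=W\nabla\Psi+\frac12yG$, and so
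\[
\Delta(\alpha G)=\tfrac12y\cdot\nabla G+\tfrac\beta2G.
\]
Put $\tau=1-t$ and $U(x,t):=\tau^{-\beta/2}G(x/\sqrt\tau)$. Then $\partial_tU=\Delta(\alpha U)$, where $\alpha$ is evaluated at $x/\sqrt\tau$.

For large $|y|$, the equation for $G$ is Kummer's equation with parameters $(\beta/2,n/2)$ in the variable $|y|^2/4\alpha_\infty$. Since $\int G^2/W<\infty$, the exponentially growing solution is absent, and $G$ is a multiple of Tricomi's function. Its integral representation \citep[Ch.~13]{NIST} gives, for large $|x|/\sqrt\tau$,
\[
U(x,t)=c\int_0^\infty e^{-s|x|^2/4\alpha_\infty}s^{\beta/2-1}(1+\tau s)^{(n-\beta)/2-1}\dif s.
\]
Thus $U$ is smooth and positive on $\{t\le1\}\setminus\{(0,1)\}$. The same is true of
\[
U_1:=\frac{D-\alpha}{D-d}\,U,\qquad U_2:=\frac{\alpha-d}{D-d}\,U.
\]
As $U_1+U_2=U$ and $dU_1+DU_2=\alpha U$, we have
\[
g:=(\partial_t-d\Delta)U_1=-(\partial_t-D\Delta)U_2.
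\]
Let $\varrho=(|x|^2+\tau)^{1/2}$. By homogeneity, and compactness of $\{\varrho=1,\ \tau\ge0\}$,
\begin{equation}\label{eq:hom}
U_1\ge c\varrho^{-\beta},\qquad|g|\le C\varrho^{-\beta-2}\le CU_1^{1+2/\beta},\qquad\text{where }1+2/\beta<r.
\end{equation}

\Step3 We localise, and add two species that record $|x|$ and $t$. Let $\chi_0\in C_c^\infty(\Omega;[0,1])$ be radial and equal to $1$ near $0$. Let $\psi_0$ be the first nonconstant radial Neumann eigenfunction of $\Omega$, with $\psi_0(0)>0$. As a function of $|x|^2$ it has a negative derivative on $[0,1)$. On $(\overline\Omega\times[0,1])\setminus\{(0,1)\}$ define
\[
u_i:=\chi_0U_i+1-\chi_0\quad(i=1,2),\qquad u_3:=1+\psi_0-\min\psi_0,\qquad u_4:=1+t.
\]
Write $\vv u'=(u_1,\dots,u_4)$ and $g_i:=(\partial_t-D_i\Delta)u_i$. The $u_i$ satisfy the Neumann condition. By \eqref{eq:hom} there is $C_0$ with
\begin{equation}\label{eq:strict}
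|g_i|<C_0(1+|\vv u'|)^r,\qquad|g_1+\dots+g_4|<C_0.
\end{equation}

The range $S$ of $\vv u'$ lies in $(0,\infty)^4$. It is closed in $\R^4$, because $u_1\to\infty$ at the omitted point. Near each point of $S$, the $g_i$ are smooth functions of $(u_3,u_4)$. To see this, note that $g_3$ is affine in $u_3$ and $g_4=1$. The functions $g_1,g_2$ vanish near $|x|=1$. Elsewhere they are smooth in $(|x|^2,t)$, which is in turn a smooth function of $(u_3,u_4)$.

Extend these local representations smoothly to balls in $(0,\infty)^4$, chosen so small that the bounds \eqref{eq:strict} persist. On $\R^4\setminus S$ take the zero map. A partition of unity then gives $\tilde{\vv f}\in C^\infty(\R^4;\R^4)$, vanishing outside $(0,\infty)^4$, with
\[
\tilde f_i(\vv u')=g_i,\qquad|\tilde f_i(\vv z')|\le C_0(1+|\vv z'|)^r.
\]

\Step4 We restore conservation of mass. Let $u_5$ solve $(\partial_t-d\Delta)u_5=-(g_1+\dots+g_4)$ with the Neumann condition and $u_5(\cdot,0)=C_0+1$. By \eqref{eq:strict}, $u_5\ge1$ for $t<1$. Choose a smooth $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$, and set
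\[
f_i(\vv z):=\eta(z_5)\tilde f_i(z_1,\dots,z_4)\quad(i\le4),\qquad f_5:=-(f_1+\dots+f_4).
\]
Then $\vv f$ vanishes on the boundary of $[0,\infty)^5$ and has the stated properties. The function $(u_1,\dots,u_5)$ solves \eqref{eq:rds} on $[0,1)$, and $u_1(0,t)=c(1-t)^{-\beta/2}$ with $c>0$.
\end{proof}

\begin{Rem}[Sharpness of the explicit ranges]
By Lemma \ref{lem:profile}(iv), as $\kappa\to\infty$ we have $r_*\to3$ if $n=1$, and $r_*\to2$ if $n\ge2$. So the exponents in Corollary \ref{cor:explicit}(a) for $n\ge2$, and in (b), are the largest that are valid for all diffusion coefficients. In particular, every superquadratic order allows blow-up already in the plane. By Lemma \ref{lem:profile}(v), the bound on $\kappa$ in (c) is also optimal.
\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion}\label{S7}
The Lyapunov conditions of order $r$ guarantee global existence for all systems of the form \eqref{eq:rds} with given $n$ and $\kappa$ if and only if $r\le r_*(n,\kappa)$. The motion of the domain does not lower the threshold, because it contributes only errors that are integrable in time to the monotonicity formula.

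Optimality refers to the class of kinetics in \S\ref{ss:lyap}. The kinetics in Theorem \ref{thm:blowup} are smooth but not polynomial, and we do not know whether mass action systems can blow up for $r$ close to $r_*$. We have not addressed bounds that are uniform in time, which require assumptions on $\Omega_t$ as $t\to\infty$, nor motions that depend on the concentrations.

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of the self-similar profile}\label{A}
\begin{proof}[Proof of Lemma \ref{lem:profile}]
By uniqueness $\Phi$ is radial, and in this proof $y$ denotes the radius. Let $P:=-y\Phi'/\Phi$. Equation \eqref{eq:profile} says that $F(\Delta\Phi)=\frac12(P-\sigma)\Phi$. Also $y^2\Delta\Phi/\Phi=P(P-n+2)-yP'$. Hence
\begin{equation}\label{eq:ric}
yP'=(P-\sigma)(P+2-\gamma)+\sigma(2-\gamma)-\tfrac12y^2F^{-1}(P-\sigma).
\end{equation}

\Step1 Since $\Delta\Phi(0)<0$, $P$ is positive for small $y>0$. At a positive zero of $P$ we would have $P'>0$, so $P>0$ throughout. Gaussian decay forces $P$ to exceed $\sigma$ somewhere. At the first point $y_0$ with $P=\sigma$ we get $0\le y_0P'=\sigma(2-\gamma)$. If $\gamma=2$, uniqueness for \eqref{eq:ric} gives $P\equiv\sigma$, contrary to $P(0)=0$. Thus $\gamma<2$, and $P'>0$ wherever $P=\sigma$. So $y_0$ is the only such point, which proves (i). Moreover $\gamma<n$, because $\sigma>0$.

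\Step2 Let $J:=y^{n-1}(D\Phi'+\frac12y\Phi)=y^{n-2}\Phi\,(\frac12y^2-DP)$. Then
\[
J'=y^{n-1}\big(\tfrac\gamma2\Phi-(D-d)(\Delta\Phi)_-\big),\qquad J(0)=0,
\]
where $s_\pm=\max(\pm s,0)$. By Gaussian decay and the mean value theorem, $J\to0$ along a sequence tending to infinity. Therefore $\frac\gamma2\int_{\R^n}\Phi=(D-d)\int_{\R^n}(\Delta\Phi)_->0$. Since $(\Delta\Phi)_-\le\sigma\Phi/2d$, we obtain $0<\gamma\le(\kappa-1)(n-\gamma)$. This completes (ii).

For $y\ge y_0$ we have $-J(y)=\frac\gamma2\int_y^\infty s^{n-1}\Phi\dif s\ge0$. Hence $P\ge y^2/2D$, and $\Phi(s)\le\Phi(y)e^{-(s^2-y^2)/4D}$ for $s\ge y\ge y_0$. Inserting this in the integral gives $-J\le Cy^{n-2}\Phi$, that is, $P\le y^2/2D+C$. Now (iii) follows, since the eigenvalues of $\nabla^2\Phi$ are among $\Phi'/y$ and $\Delta\Phi-(n-1)\Phi'/y$.

\Step3 Let $B=\sigma+2-\gamma$. If $2dB\le y^2\le2DB$, then $Bs\ge\frac12y^2F^{-1}(s)$ for all real $s$. On this interval \eqref{eq:ric} gives
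\[
yP'\ge(P-\sigma)^2+\sigma(2-\gamma).
\]
Separating variables, we obtain $\frac12\log\kappa\le\pi/\sqrt{\sigma(2-\gamma)}$. This is (iv).

\Step4 Let $n=3$, and consider the two linear equations that make up \eqref{eq:profile} when $\sigma=2$. With coefficient $d$, the regular solution is Kummer's function $M(1,\frac32,-z)$, where $z=y^2/4d$. Its Laplacian is
\[
-\frac1dM(2,\tfrac32,-z)=-\frac{e^{-z}}dM(-\tfrac12,\tfrac32,z)=\frac{e^{-z}}d\Big(\sum_{k\ge1}\frac{z^k}{(4k^2-1)k!}-1\Big),
\]
which changes sign only at $y^2=2d\kappa_3$. With coefficient $D$, the solutions with Gaussian decay are the multiples of $y^{-1}e^{-y^2/4D}$. Their Laplacian changes sign only at $y^2=2D$. Both solutions are positive and have $P=2$ where the Laplacian vanishes. They can thus be joined into a $C^2$ solution of \eqref{eq:profile} exactly when $\kappa=\kappa_3$.

By Theorem \ref{thm:KPV} and (i), $\gamma=1$ if and only if $\kappa=\kappa_3$. Monotonicity in $\kappa$ gives the equivalence in (v). Finally, with $4.6$ in place of $\kappa_3$, the first three terms of \eqref{eq:k3} sum to more than $1$. With $4.5$, the first five sum to less than $0.995$ and the rest to less than $0.003$.
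\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A priori estimates}\label{B}
Constants in this appendix and the next may depend on the data and on $T$, but not on the centres or radii of cylinders. Let $\Lambda\ge1$ be a bi-Lipschitz constant for all the maps $X_t|_{\overline\Omega_0}$, $t\le T$.

Fix $\zeta\in C^2(\overline\Omega_0)$, positive in $\Omega_0$ and equal to $\dist(\cdot,\partial\Omega_0)$ near the boundary. Then $\md\zeta=0$. Uniformly for $t\le T$ and $x,x'\in\partial\Omega_t$,
\begin{equation}\label{eq:geom}
\partial_\nu\zeta\le-c<0,\qquad|(x-x')\cdot\nu(x)|\le C|x-x'|^2.
\end{equation}

\begin{Lem}[Cut-off functions]\label{lem:cut}
For $\xi\in\overline\Omega_0$ and $R\le1$ there is $\chi=\chi_{\xi,R}\in C^2(\overline\Omega_0;[0,1])$, equal to $1$ on $B_R(\xi)$ and supported in $\{|\xi'-\xi|<2R\}$, with
\[
\md\chi=0,\qquad\partial_\nu\chi\ge0,\qquad R|\nabla\chi|+R^2|\nabla^2\chi|\le C.
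\]
\end{Lem}
\begin{proof}
Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $(-\infty,2]$ and $\eta=0$ on $[3,\infty)$. Take
\[
\chi(\xi')=\eta\Big(\frac{|\xi'-\xi|^2}{R^2}+\frac{A\zeta(\xi')}{R+A\zeta(\xi')}\Big).
\]
At boundary points with $|\xi'-\xi|<2R$, the normal derivative of the argument is at most $(C-cA)/R$. This is negative for a large fixed $A$. The other properties are immediate.
\end{proof}

\begin{Defn}[Weighted mass and dissipation]\label{def:I}
Call $(\xi,R)$ \emph{centred} if $\dist(\xi,\partial\Omega_0)\ge R$ or $\xi\in\partial\Omega_0$. In these two cases put, respectively,
\[
Y:=x-X_t(\xi),\qquad Y:=(1+A\zeta)(x-X_t(\xi)).
\]
In the second case, \eqref{eq:geom} allows us to fix $A$ so that $\partial_\nu|Y|^2\le0$ on $\partial\Omega_t$. Define
\begin{equation}\label{eq:ei}
e_i:=F(\Delta\phi)-D_i\Delta\phi=(D-D_i)(\Delta\phi)_++(D_i-d)(\Delta\phi)_-\ge0.
\end{equation}
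Given $t_1$, write $\tau=t_1-t$ and $\chi=\chi_{\xi,R/2}$, and set
\[
I(t):=\int_{\Omega_t}\chi V\phi(Y,\tau),\qquad
\mathcal D(t):=\int_{\Omega_t}\chi\Big(E\phi(Y,\tau)+\sum_iv_ie_i(Y,\tau)\Big)\ge0.
\]
\end{Defn}

\begin{Lem}[Monotonicity formula]\label{lem:mono}
If $(\xi,R)$ is centred, $0\le t<T$ and $0<\tau\le2$, then
\begin{equation}\label{eq:mono}
I'(t)+\mathcal D(t)\le C\tau^{-3/4}I(t)+CR^{-\sigma-2}\int_{B_R(\xi)}V(\cdot,t).
\end{equation}
\end{Lem}
\begin{proof}
If $\xi\in\partial\Omega_0$, then $\zeta\le C|x-X_t(\xi)|$. So in both cases
\[
|x-X_t(\xi)|\le|Y|\le C|x-X_t(\xi)|,\qquad|\nabla Y-\mathrm{Id}|\le C|Y|,\qquad|\nabla^2Y|+|\md Y|\le C.
\]
Let $\psi=\phi(Y,\tau)$ and $y=Y/\sqrt\tau$. The chain rule, the equation for $\phi$ and Lemma \ref{lem:profile}(iii) give
\[
\md\psi+D_i\Delta\psi+e_i(Y,\tau)\le C\big(|Y||\nabla^2\phi|+|\nabla\phi|\big)\le C\tau^{-1/2}(1+|y|)^3\psi.
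\]
Where $(1+|y|)^3\le\tau^{-1/4}$, the right-hand side is at most $C\tau^{-3/4}\psi$. Elsewhere $\tau^{-1}\le(1+|y|)^{12}$, and it is at most $C(1+|y|)^{9+6\sigma}\Phi(y)\le C$.

On the support of $\nabla\chi$ we have $|Y|\ge cR$, so that $\psi\le CR^{-\sigma}$ and $|\nabla\psi|\le CR^{-\sigma-1}$. Altogether,
\[
(\md+D_i\Delta)(\chi\psi)\le-\chi e_i(Y,\tau)+C\tau^{-3/4}\chi\psi+CR^{-\sigma-2}\mathbf 1_{B_R(\xi)}.
\]
Moreover $\partial_\nu(\chi\psi)\ge0$. In the first case this holds because $\chi$ vanishes near the boundary. In the second it follows from $\partial_\nu\chi\ge0$, $\partial_\nu|Y|^2\le0$ and the monotonicity of $\Phi$. Now apply \eqref{eq:transport} with $v=v_i$ and $\varphi=\chi\psi$, and sum over $i$.
\end{proof}

\begin{Lem}[Morrey estimate]\label{lem:morrey}
For every $Z=(\xi,t_0)$ and $0<\rho\le R$,
\begin{equation}\label{eq:morrey}
N_1(Z,\rho)\le CN_1(Z,R).
\end{equation}
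If $(\xi,R)$ is centred and $\rho\le R/2$, then also
\begin{equation}\label{eq:slice}
\int_{B_\rho(\xi)}V(\cdot,t)\le C\rho^\sigma N_1(Z,R)\qquad\text{for }t_0-\rho^2<t<t_0.
\end{equation}
\end{Lem}
\begin{proof}
For \eqref{eq:slice}, take $t_1=t_0+\rho^2$ and $s\in(t_0-R^2,t_0-R^2/2)$. As $\tau^{-3/4}$ is integrable, Gronwall's lemma applied to \eqref{eq:mono} gives
\[
c\rho^{-\sigma}\int_{B_\rho(\xi)}V(\cdot,t)\le I(t)\le CI(s)+CN_1(Z,R)\le CR^{-\sigma}\int_{B_R(\xi)}V(\cdot,s)+CN_1(Z,R).
\]
Averaging over $s$ proves \eqref{eq:slice}. Integration in $t$ then gives \eqref{eq:morrey} for centred pairs, since \eqref{eq:morrey} is trivial for comparable radii.

In general, let $\delta=\dist(\xi,\partial\Omega_0)$ and assume, as we may, that $\rho\le R/4$. If $\delta\ge R/4$, use the centred pair $(\xi,R/4)$. Otherwise let $\xi^*$ be a nearest boundary point, $Z^*=(\xi^*,t_0)$ and $\rho'=\max(\rho,\delta)$. Using the centred case and inclusion of cylinders in turn,
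\[
N_1(Z,\rho)\le CN_1(Z,\rho')\le CN_1(Z^*,2\rho')\le CN_1(Z^*,R/2)\le CN_1(Z,R).\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local integrability by duality}\label{C}
Fix $p>(n+2)r_*$ and put $\ell=p/r_*$. Constants may now depend on $p$, and $p',\ell'$ are the conjugate exponents.

\begin{Lem}[Localised duality estimate]\label{lem:dual}
There is $\vartheta\in(0,1)$ such that, for $Z=(\xi,t_0)$ with $t_0<T$,
\begin{equation}\label{eq:dual}
N_p(Z,R)\le C\big(N_1(Z,2R)^{1-\vartheta}N_p(Z,2R)^\vartheta+N_p(Z,2R)^{r_*}\big).
\end{equation}
\end{Lem}
\begin{proof}
Write $Q=Q_{2R}(Z)$ and $\Sigma=\Omega_0\times(t_0-4R^2,t_0)$.

\Step1 We estimate the dual solution. Fix $j$ and $0\le\theta\in C_c^\infty(Q)$ with $\|\theta\|_{L_{p'}}\le1$. Let $\psi\ge0$ solve
\[
-\md\psi-D_j\Delta\psi=\theta,\qquad\partial_\nu\psi=0,\qquad\psi(\cdot,T)=0.
\]
Then $\psi=0$ for $t\ge t_0$, and $\|\psi\|_{W^{2,1}_{p'}}\le C$ by Theorem \ref{thm:lin}. Integrating $\md\psi$ in time gives $\|\psi\|_{L_{p'}(\Sigma)}\le CR^2$.

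Put $\lambda_0:=(n+2)(1/\ell-1/p)\in(0,1)$. The parabolic Sobolev inequality at scale $R$ \citep[Ch.~II, Lem.~3.3]{LSU} yields, for $k=0,1$,
\begin{equation}\label{eq:sob}
\|\nabla^k\psi\|_{L_{\ell'}(\Sigma)}\le CR^{-k-\lambda_0}\big(R^2\|\psi\|_{W^{2,1}_{p'}(\Sigma)}+\|\psi\|_{L_{p'}(\Sigma)}\big)\le CR^{2-k-\lambda_0}.
\end{equation}

\Step2 We test the $j$th intermediate sum. Let $\omega=\chi_{\xi,R}\,\eta(t)$, where $0\le\eta\le1$, $\eta(t_0-4R^2)=0$, $\eta=1$ for $t\ge t_0-R^2$, and $|\eta'|\le CR^{-2}$. Then $\omega\psi$ vanishes at both ends of the time interval, $\partial_\nu(\omega\psi)\ge0$, and in $\Sigma$
\[
(\md+D_i\Delta)(\omega\psi)\le-\omega\theta+(D_i-D_j)\,\omega\Delta\psi+C\big(R^{-2}\psi+R^{-1}|\nabla\psi|\big)\mathbf 1_Q.
\]
Apply \eqref{eq:transport} to $v_i$ and $\omega\psi$, multiply by $a_{ij}$, sum over $i\le j$ and integrate in time. The term containing $\Delta\psi$ vanishes for $i=j$. By \eqref{eq:red}, \eqref{eq:sob} and H\"older's inequality,
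\[
a_{jj}\iint_Q\omega v_j\theta\le C\sum_{i<j}\|\omega v_i\|_{L_p(Q)}+CR^{-\lambda_0}\big(\|V\|_{L_\ell(Q)}+R^2\|V\|_{L_p(Q)}^{r_*}\big).
\]

\Step3 Taking the supremum over $\theta$ bounds $\|\omega v_j\|_{L_p(Q)}$, and induction on $j$ removes the sum on the right. We multiply by $R^{\gamma-(n+2)/p}$ and use $\gamma+2=\gamma r_*$ to get
\[
N_p(Z,R)\le C\big(N_\ell(Z,2R)+N_p(Z,2R)^{r_*}\big).
\]
Interpolating $L_\ell$ between $L_1$ and $L_p$ gives \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
Suppose $N_1(Z,R)\le\eps$, where $Z=(\xi,t_0)$. For $Z'=(\xi',t')$ let
\[
\mathsf d(Z'):=R/2-\max\big(|\xi'-\xi|,|t'-t_0|^{1/2}\big).
\]
Fix $T'<t_0$ close to $t_0$. For $0<\lambda\le1/4$ define
\[
S(\lambda):=\sup\big\{N_p(Z',\lambda\mathsf d(Z')):\ \xi'\in\overline\Omega_0,\ t'\le T',\ \mathsf d(Z')>0\big\}.
\]
Since $V$ is bounded for $t\le T'$ and $\gamma>0$, we have $S(\lambda)\to0$ as $\lambda\to0$.

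Let $\lambda\le1/8$, let $Z'$ be as in the supremum, and put $\rho=\lambda\mathsf d(Z')$. Up to a null set, $Q_{4\rho}(Z')$ is covered by at most $C(n)$ cylinders $Q_{\rho/2}(Z'')$ with $Z''$ in its closure. These centres satisfy $\frac12\mathsf d(Z')\le\mathsf d(Z'')\le\frac32\mathsf d(Z')$. Hence $N_p(Z',4\rho)\le CS(\lambda)$. Also $Q_{R/2}(Z')\subset Q_R(Z)$, so \eqref{eq:morrey} gives $N_1(Z',4\rho)\le C\eps$. By Lemma \ref{lem:dual},
\[
S(2\lambda)\le C_1\big(\eps^{1-\vartheta}S(\lambda)^\vartheta+S(\lambda)^{r_*}\big),
\]
with $C_1$ independent of $T'$.

Choose $\delta\le1$ with $C_1\delta^{r_*}\le\delta/2$, and then $\eps=\eps_p$ with $C_1\eps^{1-\vartheta}\delta^\vartheta\le\delta/2$. Then $S(\lambda)\le\delta$ implies $S(2\lambda)\le\delta$. Starting from a small dyadic $\lambda$, we reach $S(1/4)\le1$. Finally take $Z'=(\xi,T')$, let $T'\uparrow t_0$ and use Fatou's lemma.
\end{proof}

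%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Vanishing of the density}\label{D}
\begin{proof}[Proof of Proposition \ref{prop:van}]
Fix $\xi$, and fix $R$ so that $(\xi,R)$ is centred. Constants may now depend on $\xi$ and $R$. We use Definition \ref{def:I} with $t_1=T$, and proceed in six steps.

\Step1 We reduce the claim to a statement about $I$. By \eqref{eq:slice} and the bound on the total mass,
\begin{equation}\label{eq:growth}
\int_{B_\rho(\xi)}V(\cdot,t)\le C\rho^\sigma\qquad\text{whenever }0<T-t<\rho^2.
\end{equation}
By \eqref{eq:mono} and Gronwall's lemma, $I$ is bounded near $T$. The right-hand side of \eqref{eq:mono} is therefore integrable, so that
\begin{equation}\label{eq:Theta}
\Theta:=\lim_{t\uparrow T}I(t)\ \text{ exists},\qquad\int_{T-R^2}^T\mathcal D\dif t<\infty.
\end{equation}
Let $\eta\in(0,1)$ and $\rho\le R/2$. For $\eta\rho^2\le\tau\le\rho^2$ we have $\phi(Y,\tau)\ge c_\eta\rho^{-\sigma}$ on $B_\rho(\xi)$. Using \eqref{eq:growth} for $\tau<\eta\rho^2$, we find
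\[
N_1((\xi,T),\rho)\le C\eta+C_\eta\sup_{T-\rho^2<t<T}I(t).
\]
It is thus enough to prove that $\Theta=0$.

\Step2 We rescale. Take $\rho_k\to0$, and write $t=T+\rho_k^2s$ and $x=X_t(\xi)+\rho_ky$. As functions of $(y,s)$, extended by zero outside the rescaled domain, let
\[
v_i^k:=\rho_k^\gamma v_i,\qquad V^k:=\rho_k^\gamma V,\qquad g_i^k:=\rho_k^{\gamma+2}g_i,\qquad E^k:=\rho_k^{\gamma+2}E.
\]
The rescaled domains converge, locally uniformly in $(y,s)$, to a set $\mathbb H$. It is $\R^n$ if $\xi\in\Omega_0$, and otherwise a fixed open half-space with $0\in\partial\mathbb H$. Inside the rescaled domains,
\begin{equation}\label{eq:resc}
\partial_sv_i^k+\nabla\cdot(\vv a^kv_i^k)-D_i\Delta v_i^k=g_i^k,\qquad\sum_{i\le j}a_{ij}g_i^k\le C(V^k)^{r_*},
\end{equation}
where $\vv a^k=\rho_k(\vv a(x,t)-\vv a(X_t(\xi),t))$ tends to zero uniformly. By \eqref{eq:growth},
\begin{equation}\label{eq:growth2}
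\int_{|y|<L}V^k(y,s)\dif y\le CL^\sigma\qquad\text{for }0<-s<L^2.
\end{equation}
Along a subsequence, $v_i^k$ therefore converges weakly-$*$ to a nonnegative Radon measure $\mu_i$ on $\R^n\times(-\infty,0)$, supported where $y\in\overline{\mathbb H}$. Put $\mu=\sum_i\mu_i$ and $\mathcal G=\mathbb H\times(-\infty,0)$. In the sense of distributions on $\mathcal G$,
\[
g_i^k\to\Pi_i:=(\partial_s-D_i\Delta)\mu_i.
\]

Since $\gamma+\sigma=n$, both $I$ and $\int\mathcal D\dif t$ are invariant under the rescaling. By \eqref{eq:Theta}, the integral of $\mathcal D$ over $(T-L^2\rho_k^2,T)$ tends to zero for each $L$. Moreover $Y/\rho_k\to y$ locally uniformly, and $\chi=1$ on bounded sets of $y$ for large $k$. As $\phi$ is positive and $e_i$ is continuous, it follows that $E^k\to0$ locally in $L_1$, and that
\begin{equation}\label{eq:nodiss}
\sum_i\Pi_i=0\ \text{ in }\mathcal G,\qquad\int e_i(y,-s)\dif\mu_i=0\ \text{ for each }i.
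\end{equation}

\Step3 We estimate the mass near a hypersurface. Let $\omega\ge0$ have compact support in $\R^n\times(-\infty,0)$. Suppose that $\omega$ and a function $b$ are bounded in $C^{2,1}$ on $\supp\omega$, uniformly in $k$. Suppose also that $\partial_\nu\omega\ge0$ and $\omega b=0$ on the rescaled boundary. For $0<\delta\le1$ and $A=1+\sup_{\supp\omega}|b|$, the function $\varphi=\omega\,(A-\sqrt{b^2+\delta^2})$ satisfies $\varphi\ge0$, $\partial_\nu\varphi\ge0$ and
\[
(\partial_s+\vv a^k\cdot\nabla+D_i\Delta)\varphi\le C\mathbf 1_{\supp\omega}-d\,\omega\frac{\delta^2|\nabla b|^2}{(b^2+\delta^2)^{3/2}}.
\]
We insert $\varphi$ in the rescaled form of \eqref{eq:transport}, sum over $i$, and use $E^k\ge0$ and \eqref{eq:growth2}. This gives
\begin{equation}\label{eq:slab}
\iint_{\{|b|<\delta\}}\omega|\nabla b|^2V^k\le C\delta.
\end{equation}

If $\xi\in\partial\Omega_0$, apply \eqref{eq:slab} with $b=\zeta/\rho_k$, and with $\omega$ equal to $\chi_{\xi,L\rho_k}$ times a cut-off function in $s$. In the variable $y$ we have $|\nabla b|\ge c$ on $\{b<1\}$ for large $k$, and $b$ is comparable to the distance from the rescaled boundary. Letting $k\to\infty$ and then $\delta\to0$, with $L$ arbitrary, we obtain
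\begin{equation}\label{eq:nobd}
\mu(\partial\mathbb H\times(-\infty,0))=0.
\end{equation}

From now on let
\[
b(y,s):=|y|-y_0\sqrt{-s},\qquad\Gamma:=\mathcal G\cap\{b=0\}.
\]
Applying \eqref{eq:slab} with $\omega\in C_c^\infty(\mathcal G\setminus\{y=0\})$ gives
\begin{equation}\label{eq:slab2}
\mu(\mathcal K\cap\{|b|<\delta\})\le C_{\mathcal K}\,\delta\qquad\text{for compact }\mathcal K\subset\mathcal G\setminus\{y=0\}.
\end{equation}
In particular $\mu(\Gamma)=0$.

By Lemma \ref{lem:profile}(i), $\Delta\phi(y,-s)$ has the sign of $b$. Hence \eqref{eq:ei} and \eqref{eq:nodiss} show that $\mu=\mu^-+\mu^+$, where
\[
\mu^-:=\sum_{D_i=d}\mu_i\ \text{ is concentrated on }\{b<0\},\qquad\mu^+:=\sum_{D_i=D}\mu_i\ \text{ is concentrated on }\{b>0\}.
\]
The distributions $\Pi^-:=(\partial_s-d\Delta)\mu^-$ and $\Pi^+:=(\partial_s-D\Delta)\mu^+$ add up to zero in $\mathcal G$. Each vanishes on one side of $\Gamma$, so both are supported on $\Gamma$.

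\Step4 We find a cylinder that meets $\Gamma$ and in which $\Pi^\pm$ are measures. For small $\delta$, a fixed compact piece of $\Gamma$ with nonempty relative interior contains at least $c\delta^{-n-1}$ points $(\bar y,\bar s)$ whose boxes
\[
\mathcal B=\{|y-\bar y|\le\delta,\ |s-\bar s|\le\delta^2\}
\]
are pairwise disjoint. All these boxes lie in $\mathcal K\cap\{|b|<C\delta\}$ for a fixed compact $\mathcal K\subset\mathcal G\setminus\{y=0\}$. By \eqref{eq:slab2}, one of them has $\mu(\mathcal B)\le C\delta^{n+2}$. As $\mathcal B$ is compact, $\iint_{\mathcal B}V^k\le2C\delta^{n+2}$ for large $k$.

Let $Z_k$ be the point with rescaled coordinates $(\bar y,\bar s)$, and let $R_k=\delta\rho_k/2\Lambda$. Since $\vv a^k\to0$, for large $k$ the rescaled image of $Q_{R_k}(Z_k)$ lies in $\mathcal B$, and that of $Q_{R_k/8}(Z_k)$ contains
\[
\mathcal P:=\{|y-\bar y|<\delta',\ \bar s-\delta'^2<s<\bar s\},\qquad\delta'=\delta/32\Lambda^2.
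\]
Consequently $N_1(Z_k,R_k)\le C\delta^{-\sigma-2}\delta^{n+2}=C\delta^\gamma$, with $C$ independent of $\delta$. Fix $p>(n+2)r_*$, and then $\delta$ with $C\delta^\gamma\le\eps_p$. Proposition \ref{prop:eps} shows that $V^k$ is bounded in $L_p(\mathcal P)$.

By \eqref{eq:resc}, each distribution $\sum_{i\le j}a_{ij}\Pi_i$ is then bounded above in $\mathcal P$ by an integrable function. It is therefore a signed Radon measure there. Since $a_{jj}>0$, induction on $j$ shows that every $\Pi_j$, and so $\Pi^\pm$, is a signed Radon measure in $\mathcal P$.

\Step5 We show that $\Pi^\pm=0$ in $\mathcal P$. Let $\omega\in C_c^\infty(\mathcal P)$ and $\lambda>0$. As $|\nabla b|=1$,
\[
e^{-\lambda b}(\partial_s+d\Delta)(\omega^2e^{\lambda b})\ge d\lambda^2\omega^2-C\lambda|\omega|-C\ge-C',
\]
with $C'$ independent of $\lambda$. Since $\Pi^-$ is a measure supported where $b=0$,
\[
\langle\Pi^-,\omega^2\rangle=\langle\Pi^-,\omega^2e^{\lambda b}\rangle=-\int(\partial_s+d\Delta)(\omega^2e^{\lambda b})\dif\mu^-\le C'\int_{\supp\omega}e^{\lambda b}\dif\mu^-.
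\]
The last integral tends to zero as $\lambda\to\infty$, because $\mu^-$ is concentrated on $\{b<0\}$. Thus $\langle\Pi^-,\omega^2\rangle\le0$. The same argument with $-b$ and $D$ gives $\langle\Pi^+,\omega^2\rangle\le0$. The two numbers add up to zero, so both vanish. By polarisation, $\Pi^\pm=0$ in $\mathcal P$.

\Step6 We conclude by analyticity. The measure $\mu^-$ solves a heat equation in the open set $\mathcal O=\mathcal P\cup(\mathcal G\cap\{b<0\})$. It is therefore a smooth function there, real analytic in $y$. Let $J=(\bar s-\eta,\bar s)$ with $\eta>0$ small. For $s\in J$, the time slice of $\mathcal O$ is the union of two intersecting convex open sets, so it is connected. It contains an open set on which $b>0$, and $\mu^-$ vanishes on that set. Hence $\mu^-=0$ on $\mathbb H\times J$.

It follows that $\Pi^+=-\Pi^-=0$ on $\mathbb H\times J$. So $\mu^+$ solves a heat equation there and vanishes where $b<0$. By analyticity it also vanishes on $\mathbb H\times J$. With \eqref{eq:nobd}, we get $\mu(\R^n\times J)=0$.

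Let $J'\subset J$ be a compact interval of positive length. Since $|Y|\ge\rho_k|y|$ and $\Phi$ is nonincreasing,
\[
\Theta|J'|=\lim_{k\to\infty}\int_{J'}I(T+\rho_k^2s)\dif s\le\limsup_{k\to\infty}\int_{J'}\int_{\R^n}V^k\phi(y,-s)\dif y\dif s.
\]
The contribution of $|y|\le L$ tends to zero for each $L$. That of $|y|>L$ is small for large $L$, uniformly in $k$, by \eqref{eq:growth2} and the Gaussian decay of $\Phi$. Therefore $\Theta=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
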